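# Optimal Bochner–Riesz exponents for planar convex domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\kappa$ and $p$ we determine the smallest Bochner–Riesz critical index on $L^p(\mathbb R^2)$ that a convex domain of affine dimension $\kappa$ can have. The main tool is an $L^{1+\beta}$ estimate for the Nikodym maximal function over any set of directions of Assouad dimension $\beta$. The results answer a question of Roy and a question of Orponen and Roy.

## 1. Introduction

A *convex domain* is a bounded open convex set $\Omega\subset\mathbb R^2$ containing $0$. Let $\rho$ be its Minkowski functional and $B^\alpha_\Omega$ the operator with multiplier $(1-\rho)_+^\alpha$. For $2\le p<\infty$ put
$$\alpha_\Omega(p)=\inf\{\alpha>0: B_\Omega^\alpha\text{ is bounded on }L^p\},\qquad p_\Omega=\sup\{p:\alpha_\Omega(p)=0\}.$$
The range $1<p\le 2$ follows by duality. A *$\delta$-cap* is the set of boundary points at distance less than $\delta$ from a supporting line. If $N(\Omega,\delta)$ caps are needed to cover $\partial\Omega$, the *affine dimension* is
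$$\kappa_\Omega=\limsup_{\delta\to0}\frac{\log N(\Omega,\delta)}{\log(1/\delta)}\in[0,\tfrac12].$$

### Previous results

Seeger and Ziesler [SZ] proved
$$\alpha_\Omega(p)\le\kappa_\Omega(1-4/p)_+, \tag{1.1}$$
with equality for some domain of each dimension. This identifies the worst domains, and later work sought the best ones.

Cladek [Cl], for $0<\kappa\le1/6$, and Roy [R], for $0<\kappa<1/2$, constructed domains of dimension $\kappa$ for which (1.1) is not sharp. Roy asked whether (1.1) is sharp for every domain of dimension $1/2$. Orponen and Roy [OR] found the first domain of positive dimension with $p_\Omega>4$. It has $\kappa_\Omega=1/6$ and $p_\Omega\ge6$.

### New results

**Theorem 1.** For $0<\kappa\le 1/2$ and $2\le p<\infty$,
$$\min_{\Omega:\ \kappa_\Omega=\kappa}\alpha_\Omega(p)=\max\Big\{0,\ \frac{3\kappa}4-\frac{1+\kappa}p,\ \kappa-\frac2p\Big\}.$$
Consequently
$$\max_{\Omega:\ \kappa_\Omega=\kappa}p_\Omega=\frac43\Big(1+\frac1\kappa\Big).$$

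For $\kappa=1/6$ the optimal exponent is therefore $28/3$, and $p_\Omega\ge6$ is possible exactly when $\kappa\le2/7$. For $\kappa=1/2$ the minimum equals the upper bound (1.1). So every domain of dimension $1/2$ has the critical indices of the disc, which answers Roy's question.

We prove a more precise statement. Let
$$\Phi_{\kappa,\sigma}(p)=\max\Big\{0,\ \kappa\Big(\frac12-\frac1p\Big)-\frac{1-\sigma}p,\ \kappa\Big(1-\frac1p\Big)-\frac{1+\sigma}p\Big\}.$$

**Theorem 2.** Let $0<\kappa\le1/2$.

(a) If $\kappa_\Omega=\kappa$, there is $\sigma\in[\kappa,1-\kappa]$ such that $\alpha_\Omega\ge\Phi_{\kappa,\sigma}$ on $[2,\infty)$.

(b) For every $\sigma\in[\frac{1+\kappa}3,1-\kappa]$ there is a convex domain with $\kappa_\Omega=\kappa$ and $\alpha_\Omega=\Phi_{\kappa,\sigma}$ on $[2,\infty)$.

*Proof of Theorem 1 from Theorem 2.* The last two terms in $\Phi_{\kappa,\sigma}$ have average $3\kappa/4-(1+\kappa)/p$, and the last term is at least $\kappa-2/p$. This gives the lower bound.

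For equality, let $\sigma$ be the point of $[\frac{1+\kappa}3,1-\kappa]$ nearest to $\kappa p/4$. If $\sigma=\kappa p/4$, the two terms coincide. If $\sigma=1-\kappa<\kappa p/4$, the last one is larger and equals $\kappa-2/p$. If $\sigma=\frac{1+\kappa}3>\kappa p/4$, both are negative. ∎

Theorem 2(b) needs a new maximal estimate. For a set of slopes $\Theta\subset[0,1]$ and $0<\delta\le1$, put $T_t=\{(x,y):|x|\le1,\ |y-tx|\le\delta\}$ and
$$\mathcal N_{\Theta,\delta}f(z)=\sup_{t\in\Theta}\frac1{|T_t|}\int_{z+T_t}|f|.$$
Call $A\subset\mathbb R$ *$(\beta,C_0)$-regular* if, for all $0<r\le R$, each subset of $A$ of diameter at most $R$ can be covered by $C_0(R/r)^\beta$ intervals of length $r$. The Assouad dimension $\dim_{\rm A}\Theta$ is the infimum of the $\beta$ for which $\Theta$ is $(\beta,C_0)$-regular for some $C_0$.

**Theorem 3.** If $0<\beta\le1$ and $\dim_{\rm A}\Theta\le\beta$, then
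$$\|\mathcal N_{\Theta,\delta}\|_{L^p\to L^p}\lesssim_{\Theta,\varepsilon}\delta^{-\varepsilon}\qquad\text{for all }p\ge1+\beta,\ \varepsilon>0.$$

The case $\beta=1$ is due to Córdoba [C1]. The exponent $1+\beta$ appears for radial functions in Duoandikoetxea–Vargas [DV]. Orponen and Roy [OR] proved the case $\beta\ge1/2$, even with quasi-Assouad dimension, and showed that the quasi-Assouad version fails for $\beta=1/3$. They raised Theorem 3 for $\beta<1/2$ as an open problem, and that range is new here. By their lower bound, $1+\beta$ is sharp for every Ahlfors $\beta$-regular set.

### Methods and related work

The proof of Theorem 3 uses the phase-space branching functions of Cohen, Pohoata and Zakharov [CPZ] and a high–low argument as in [GSW]. We differentiate the branching function, prove a dichotomy for its derivatives, and integrate along a path with one corner. The arithmetic input is Lemma 4, which is in the spirit of the flattening theorems in [H, S].

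Optimal Furstenberg estimates for "spread-out" directions are proved by Orponen and Shmerkin [OS], and in a companion paper of Cohen, Shmerkin, Wang and Zakharov described there. In Theorem 3 the directions through a point form an arbitrary subset of $\Theta$, which need not be spread out. We do not use those estimates.

As in [R] and [ŁW], our examples are built from $\Lambda(q)$ sets. Chang et al. [C+] passed from decoupling in $L^q(\mathbb R)$ to decoupling in $L^{3q}(\mathbb R^2)$. We obtain a square function estimate in $L^{2q}(\mathbb R^2)$, and we let lengths and slopes contract at different rates.

Apart from textbook results, the proofs use only (1.1) and theorems of Bourgain and Rubio de Francia, stated where needed. We write $e(x)=e^{2\pi ix}$, and $\|m\|_{M_p}$ for the $L^p$ multiplier norm.

## 2. Large Fourier coefficients on a regular set

Regularity passes to subsets and affine images. If $A$ is $(\beta,C_0)$-regular with $\beta\le1$, then $\{\lfloor a\rfloor:a\in A\}$ is $(\beta,4C_0)$-regular.

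**Lemma 4.** Given $0<\beta\le1$, $C_0$ and $\varepsilon>0$, there are $C$ and $L$ with the following property. Let $\lambda\ge1$, and let $\Gamma$ be a $1$-separated $(\beta,C_0)$-regular set of diameter at most $\lambda$. Let $\mu$ be a probability measure on $[0,1]$ giving mass at most $M/\lambda$ to each interval of length $1/\lambda$. If $|\widehat\mu|\ge\tau>0$ on $\Gamma$, then
$$\#\Gamma\le C\lambda^\varepsilon\tau^{-L}M^\beta .$$

*Proof.* Let $B$ be a large integer, $K=\log B$ and $N=\lceil K^6\rceil$. In this proof $o(1)$ refers to $B\to\infty$, with $\beta$ and $C_0$ fixed.

**Step 1: one digit.** We claim that each nonempty $(\beta,4C_0)$-regular set $A\subset\{0,\dots,B-1\}$ carries a probability measure $\nu_A$ with
$$\int_0^1|\widehat{\nu_A}|^N\le B^{o(1)}(\#A)^{-1/\beta}. \tag{2.1}$$
Assume $\#A>1$. Let $d_1$ be the least positive element of $A-A$, and $d_{u+1}$ the least element that is at least $Kd_u$. This stops after $r=o(\log B)$ terms. Put $d_{r+1}=\infty$.

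A subset of $A$ of diameter less than $d_{u+1}$ has diameter less than $Kd_u$. It therefore splits into at most $8C_0K^\beta$ sets of diameter less than $d_u$. Hence $\#A\le(8C_0K^\beta)^r$.

Let $Z=\{\xi\in[0,1]:\operatorname{dist}(d_u\xi,\mathbb Z)\le1/K\text{ for all }u\le r\}$. The $u$-th condition defines intervals of length $2/(Kd_u)\ge1/d_{u+1}$. Those meeting an interval $J$ with $|J|\ge1/d_u$ have total length at most $6|J|/K$. By induction,
$$|Z|\le(6/K)^r\le B^{o(1)}(\#A)^{-1/\beta}.$$

Let $\nu_A$ be uniform on a set of at most $2r\le K$ points of $A$ realizing all the differences $d_u$. For $\xi\in[0,1]\setminus Z$,
$$1-|\widehat{\nu_A}(\xi)|^2=\sum_{a,a'}\nu_A(a)\nu_A(a')\big(1-\cos2\pi(a-a')\xi\big)\ge K^{-4}.$$
For such $\xi$ we get $|\widehat{\nu_A}(\xi)|^N\le e^{-K^2/2}\le B^{-1/\beta}$. This proves (2.1).

**Step 2: many digits.** Choose $n$ with $B^{n-1}\le\lambda<B^n$. Regard the distinct integers $\lfloor\gamma-\min\Gamma\rfloor$, $\gamma\in\Gamma$, as the leaves of the tree of their $n$-digit expansions in base $B$. The digits of the children of any vertex form a $(\beta,4C_0)$-regular set.

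Dyadic pigeonholing, from the leaves upward, gives a subtree in which every vertex of depth $s-1$ has between $R_s$ and $2R_s$ children, where
$$R_1\cdots R_n\ge(2+2\log_2B)^{-n}\,\#\Gamma .$$
Descend this subtree at random, using the measures of Step 1. This defines a probability measure $\nu$ on $\Gamma$.

Let $a_1,\dots,a_N$ be independent random leaves. If $\sum_la_l=z$, then for each $s$ the sum $\sum_l\lfloor a_l/B^{n-s}\rfloor$ takes one of $N$ values determined by $z$. Given the first $s-1$ digits of all the $a_l$, their $s$-th digits are independent. By Fourier inversion, Hölder's inequality and (2.1), the sum of these digits takes any given value with probability at most $B^{o(1)}R_s^{-1/\beta}$. Fixing $B$ large in terms of $\beta,C_0,\varepsilon$, we obtain
$$P:=\max_z\mathbb P\Big(\sum_la_l=z\Big)\le\prod_{s=1}^n NB^{o(1)}R_s^{-1/\beta}\lesssim\lambda^\varepsilon(\#\Gamma)^{-1/\beta}. \tag{2.2}$$

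**Step 3: duality.** Choose unimodular $c_\gamma$ so that $F(x)=\sum_\gamma\nu(\gamma)c_\gamma e(-\gamma x)$ satisfies $\int F\,d\mu\ge\tau$. Put $w(x)=(1+x^2)^{-1}$ and $w_\lambda(x)=\lambda w(\lambda x)$.

The frequencies of $F^N$ lie in an interval of length $N\lambda$, so $|F^N|^2\lesssim|F^N|^2*w_\lambda$. Also $\mu*w_\lambda\lesssim Mw$. The absolute values of the coefficients of $F^N$ sum to at most $1$, and those with frequency in any unit interval sum to $O(P)$. Since $\widehat w$ decays exponentially,
$$\tau^{2N}\le\int|F^N|^2\,d\mu\lesssim M\int|F^N|^2w\lesssim MP .$$
Together with (2.2), this proves the lemma with $L=2N$. ∎

## 3. Proof of Theorem 3

### 3.1. Reduction

It suffices to prove, for $(\beta,C_0)$-regular $\Theta$ and dyadic $\delta$, that
$$\lambda^{1+\beta}|F|\lesssim_\varepsilon\delta^{-\varepsilon}|E|,\qquad F=\{\mathcal N_{\Theta,\delta}1_E>\lambda\}, \tag{3.1}$$
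whenever $E\subset[0,1)^2$ is a union of dyadic $\delta$-squares.

Indeed, the operator is local at scale $1$. Also $\mathcal Nf\lesssim\mathcal N\tilde f$ for the step function $\tilde f=\sum_Q(\delta^{-2}\int_Q|f|)1_{3Q}$, where $Q$ runs over the dyadic $\delta$-squares. Marcinkiewicz interpolation with $L^\infty$ then gives the theorem for $p>1+\dim_{\rm A}\Theta$. Interpolation with the trivial $L^1$ bound $O(\delta^{-1})$ gives the endpoint.

Suppose (3.1) fails. Then along some sequence $\delta\to0$ we have $|E|=\delta^{s_E+o(1)}$, $|F|=\delta^{s_F+o(1)}$ and $\lambda=\delta^{s_\lambda+o(1)}$, where
$$s_E>s_F+(1+\beta)s_\lambda. \tag{3.2}$$
Choose measurably, for $z\in F$, a slope $t(z)\in\Theta$ for which the average of $1_E$ exceeds $\lambda$. Pick $z$ uniformly in $F$, and then $(x,y)$ uniformly in $E\cap(z+T_{t(z)})$. Let $\mathbb P$ be the law of $\omega=(x,y,t(z))$. Given $z$, the variable $x$ has density at most $1/\lambda$.

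### 3.2. The branching function

Let $\mathcal D=\{(i,j,k)\in[0,1]^3:k\le i+j\}$, ordered coordinatewise, and write $[x]_i=\delta^i\lfloor\delta^{-i}x\rfloor$. For $\mathbf v=(i,j,k)\in\mathcal D$, the *$\mathbf v$-cells* are the level sets of
$$(x,y,t)\mapsto\big([x]_i,\ [t]_j,\ [\,y-[t]_jx\,]_k\big).$$
Let $N_{\mathbf v}(G)$ be the number of $\mathbf v$-cells meeting $G$. Put
$$d_{\mathbf v}(\omega,\omega')=\delta^{-i}|x'-x|+\delta^{-j}|t'-t|+\delta^{-k}|y'-y-t(x'-x)|,$$
and call a set *$\mathbf v$-bounded* if $d_{\mathbf v}=O(1)$ on it. We use three facts.

* **(C1)** The relation $d_{\mathbf v}=O(1)$ is symmetric and transitive. Each $\mathbf v$-cell is $\mathbf v$-bounded, and each $\mathbf v$-bounded set meets $O(1)$ $\mathbf v$-cells.
* **(C2)** If $\mathbf v\le\mathbf w$, then $d_{\mathbf v}\le d_{\mathbf w}$. Always $d_{\mathbf v\vee\mathbf w}\le d_{\mathbf v}+d_{\mathbf w}$.
* **(C3)** An $(i,j,k)$-cell meets $O(\delta^{-(i'-i)_+-(j'-j)_+-(k'-k)_+})$ cells of type $(i',j',k')$.

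Fact (C1) follows from $\delta^{i+j}\le\delta^k$, and (C2) is immediate. For (C3), first choose $[x]_{i'}$ and $[t]_{j'}$. Then $y-[t]_{j'}x$ varies by $O(\delta^k+\delta^{\max(i,i')+\min(j,j')})=O(\delta^{\min(k,k')})$.

**Lemma 5.** Along a subsequence, there are sets $G=G_\delta\subset E\times\Theta$ with $\mathbb P(G)=\delta^{o(1)}$, and a function $h$ on $\mathcal D$, such that
$$N_{\mathbf v}(G)=\delta^{-h(\mathbf v)+o(1)},\qquad N_{\mathbf w}(G\cap Q)\le\delta^{h(\mathbf v)-h(\mathbf w)-o(1)}, \tag{3.3}$$
uniformly over $\mathbf v\le\mathbf w$ and $\mathbf v$-bounded sets $Q$. The function $h$ is nondecreasing and $1$-Lipschitz for the $\ell^1$ norm, and
$$h(\mathbf v\vee\mathbf w)+h(\mathbf v\wedge\mathbf w)\le h(\mathbf v)+h(\mathbf w)\qquad(\mathbf v,\mathbf w,\mathbf v\wedge\mathbf w\in\mathcal D). \tag{3.4}$$

*Proof.* Fix $n$ and consider only cells of types in $\mathcal D_n=\mathcal D\cap n^{-1}\mathbb Z^3$. There are $O(\delta^{-3})$ relevant cells of each type. Discard those of probability less than $\delta^4$ and pigeonhole. This gives a set $G_0$ with $\mathbb P(G_0)=\delta^{o(1)}$, and numbers $p_{\mathbf v}$, such that every $\mathbf v$-cell meeting $G_0$ has probability in $[p_{\mathbf v},2p_{\mathbf v}]$.

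Starting with $G=G_0$, repeatedly delete any cell $Q$ that meets $G$ and satisfies
$$\mathbb P(G\cap Q)<\frac{\mathbb P(G_0)\,\mathbb P(Q)}{2\,\#\mathcal D_n}.$$
At most half the mass is lost. Afterwards $\mathbb P(G\cap Q)=\delta^{o(1)}p_{\mathbf v}$ for every $\mathbf v$-cell $Q$ meeting $G$. Thus $N_{\mathbf v}(G)=\delta^{o(1)}/p_{\mathbf v}$.

If $\mathbf v\le\mathbf w$, the union of the $\mathbf w$-cells meeting a $\mathbf v$-bounded set $Q$ is $\mathbf v$-bounded. Its intersection with $G$ has mass $O(p_{\mathbf v})$, so $N_{\mathbf w}(G\cap Q)\le\delta^{-o(1)}N_{\mathbf w}(G)/N_{\mathbf v}(G)$.

Now let $n\to\infty$ slowly as $\delta\to0$. Rounding coordinates up and using (C3) extends the last inequality to all of $\mathcal D$. By (C3) and the Arzelà–Ascoli argument, $\log N_{\mathbf v}(G)/\log(1/\delta)$ converges uniformly along a subsequence to a nondecreasing $1$-Lipschitz function $h$. This gives (3.3).

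The intersection of a $\mathbf v$-cell and a $\mathbf w$-cell is $(\mathbf v\vee\mathbf w)$-bounded. Counting such pairs inside each $(\mathbf v\wedge\mathbf w)$-cell by (3.3) gives (3.4). ∎

By (3.4), increments of $h$ in one variable do not increase when the other variables increase. We also have
$$h(1,0,1)\le2-s_E,\qquad h(0,j,j)\ge j-s_F,\qquad h(1,1,1)-h(0,1,1)\ge1-s_\lambda. \tag{3.5}$$

The first inequality holds because $(x,y)\in E$. For the second, if $\omega$ lies in a given $(0,j,j)$-cell, then $z$ lies within $O(\delta^j)$ of a fixed bounded segment. So the cell has probability $O(\delta^j/|F|)$.

For the third, fix $z$. Then $\omega$ lies in a $(0,1,1)$-bounded set. By (3.3), the event $\omega\in G$ confines $x$ to a set of measure at most $\delta^{1+h(0,1,1)-h(1,1,1)-o(1)}$. Now use the density bound $1/\lambda$ and $\mathbb P(G)=\delta^{o(1)}$.

### 3.3. Derivatives

Put $H(i,j)=h(i,j,i+j)$ on the triangle $i,j\ge0$, $i+j\le1$.

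**Lemma 6.** Almost every interior point $(i,j)$ is *good*, in the following sense. The function $H$ is differentiable there, and there are $a,b,c\in[0,1]$ such that, with $\mathbf v=(i,j,i+j)$,
$$h(\mathbf v+r\mathbf u)=h(\mathbf v)+r\,(a,b,c)\cdot\mathbf u+o(r)\qquad(r\downarrow0) \tag{3.6}$$
for $\mathbf u=(1,0,0),(0,1,0),(1,0,1),(0,1,1),(1,1,1)$.

*Proof.* Let $A_r(i,j)=r^{-1}\big(h(i+r,j,i+j)-H(i,j)\big)$, which is nonincreasing in $j$. For almost every $i$, the derivative $\partial_1h(i,j'',k'')$ exists for all rational $j'',k''\in[0,1]$ with $k''<i+j''$. Fix such an $i$. Let $\underline a(j)\le\overline a(j)$ be the lower and upper limits of $A_r(i,j)$ as $r\downarrow0$.

Given $j<j'$, choose rationals with $j<j''<j'$ and $i+j<k''<i+j''$. By (3.4),
$$\underline a(j)\ge\partial_1h(i,j'',k'')\ge\overline a(j').$$
So, outside a countable set of $j$, the monotone functions $\underline a$ and $\overline a$ are continuous and have a common value $a$. For fixed $j'>j$ and small $r$ we have $A_r(i,j')\le A_r(i,j+r)\le A_r(i,j)$. Hence also $A_r(i,j+r)\to a$.

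Where $H$ is differentiable, it follows that
$$h(\mathbf v+r(1,1,1))=H(i,j+r)+rA_r(i,j+r)=h(\mathbf v)+r(\partial_jH+a)+o(r).$$
Exchanging the roles of $i$ and $j$ defines $b$ and gives the same expansion with coefficient $\partial_iH+b$. Take $c=\partial_iH-a=\partial_jH-b$, and apply the theorems of Rademacher and Fubini. ∎

At good points, (3.4) shows that
$$b(i,j)\text{ is nonincreasing in }i,\qquad a(i,j)\ge\partial_1h(i,1,1), \tag{3.7}$$
the latter whenever the derivative exists.

### 3.4. The local dichotomy

**Lemma 7.** At a good point, either $b\le\beta(1-a)$ or $c=1$.

*Proof.* Suppose $\varepsilon_1:=\frac12(b-\beta(1-a))>0$. Given $\varepsilon>0$, fix $r$ so small that the errors in (3.6), for all increments $r'\le r$, are at most $\varepsilon r$. Put $\Delta=\delta^r$. Write $\lessapprox$ for an inequality that holds for small $\delta$ up to a factor $\Delta^{-C\varepsilon}$, with $C$ independent of $\varepsilon$.

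**Rescaling.** Let $\mathbf v=(i,j,k)$, where $k=i+j$. By (3.3), for some $\mathbf v$-cell $Q$ the set $G\cap Q$ meets $\gtrapprox\Delta^{-a-b-c}$ cells of type $\mathbf v+(r,r,r)$. If $Q$ has label $(x_0,t_0,y_0)$, map it onto $[0,1)^3$ by
$$X=\delta^{-i}(x-x_0),\qquad T=\delta^{-j}(t-t_0),\qquad Y=\delta^{-k}(y-t_0x-y_0).$$
Then $d_{\mathbf v+r\mathbf u}$ becomes
$$\Delta^{-u_1}|X'-X|+\Delta^{-u_2}|T'-T|+\Delta^{-u_3}|Y'-Y-T(X'-X)|.$$

Let $\mathcal X,\mathcal T,\mathcal P,\mathcal L,\mathcal I$ be the sets of values on $G\cap Q$ of, respectively,
$$X,\qquad T,\qquad (X,Y),\qquad (T,Y-TX),\qquad (X,Y,T),$$
with every coordinate rounded down to $\Delta\mathbb Z$. By (3.3) and (3.6),
$$\#\mathcal P\lessapprox\Delta^{-a-c},\qquad\#\mathcal L\lessapprox\Delta^{-b-c},\qquad\#\mathcal I\gtrapprox\Delta^{-a-b-c}. \tag{3.8}$$
In the same way, for intervals $J$ with $\Delta\le|J|\le1$,
$$\#(\mathcal X\cap J)\lessapprox(|J|/\Delta)^a,\qquad\#(\mathcal T\cap J)\lessapprox(|J|/\Delta)^b. \tag{3.9}$$
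Since $\#\mathcal I\lesssim\#\mathcal X\,\#\mathcal L$, we have $\#\mathcal X\gtrapprox\Delta^{-a}$. So the uniform probability measure $\mu$ on $\mathcal X$ satisfies $\mu(J)\lessapprox|J|^a$. The set $\mathcal T$ is $(\beta,4C_0)$-regular.

**Cancellation.** For $1\le|\xi|\le\Delta^{-1}$ consider the matrix $\mathsf A_\xi=(e(\xi TX))_{T\in\mathcal T,X\in\mathcal X}$. Schur's test for $\mathsf A_\xi\mathsf A_\xi^*$ gives
$$\|\mathsf A_\xi\|^2\le\#\mathcal X\,\max_{T'}\sum_T|\widehat\mu(\xi(T'-T))|.$$
Fix $T'$. Apply Lemma 4, with exponent $\varepsilon_1$ and $M\lessapprox|\xi|^{1-a}$, to a maximal $1$-separated set of the points $\xi(T'-T)$ at which $|\widehat\mu|\ge\tau$. This set has $\lessapprox\tau^{-L}|\xi|^{b-\varepsilon_1}$ elements. By (3.9), each accounts for $\lessapprox(|\xi|\Delta)^{-b}$ values of $T$. So the sum is $\lessapprox\Delta^{-b}(\tau+\tau^{-L}|\xi|^{-\varepsilon_1})$. Taking $\tau=|\xi|^{-\varepsilon_1/(L+1)}$ gives
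$$\|\mathsf A_\xi\|\lessapprox|\xi|^{-\eta}\Delta^{-(a+b)/2},\qquad\eta=\frac{\varepsilon_1}{2L+2}. \tag{3.10}$$
The exponent $\eta>0$ does not depend on $\varepsilon$.

**High and low frequencies.** Fix a Schwartz function $\phi\ge0$ with $\phi\ge1$ on $[-10,10]$ and $\operatorname{supp}\widehat\phi\subset[-1,1]$. Put
$$f_X(y)=\sum_{Y:(X,Y)\in\mathcal P}\phi\Big(\frac{y-Y}\Delta\Big),\qquad g_T(y)=\sum_{Z:(T,Z)\in\mathcal L}\phi\Big(\frac{y-Z}\Delta\Big).$$
For each $(X,Y,T)\in\mathcal I$ there is $(T,Z)\in\mathcal L$ with $|Y-TX-Z|\le4\Delta$. Therefore
$$\Delta\,\#\mathcal I\lesssim\sum_{X,T}\int f_X(y)g_T(y-TX)\,dy=\int_{|\xi|\le1/\Delta}\sum_{X,T}e(\xi TX)\widehat{f_X}(\xi)\overline{\widehat{g_T}(\xi)}\,d\xi .$$
Let $\Lambda=\Delta^{-(1-c)/2}$. The region $|\xi|\le\Lambda$ contributes $O(\Lambda\Delta^2\,\#\mathcal P\,\#\mathcal L)$. By Cauchy–Schwarz and Plancherel, the rest contributes
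$$\lesssim\Delta(\#\mathcal P\,\#\mathcal L)^{1/2}\sup_{\Lambda\le|\xi|\le1/\Delta}\|\mathsf A_\xi\|.$$
Inserting (3.8) and (3.10), we find
$$1\lessapprox\Delta^{(1-c)/2}+\Delta^{\eta(1-c)/2}.$$
Let $\delta\to0$ and then $\varepsilon\to0$. This forces $c=1$. ∎

### 3.5. Integration

Define
$$V(i,j)=H(i,j)-2i-j,\qquad U(i)=\min_{0\le j\le1-i}V(i,j),\qquad\psi(i)=1-\partial_1h(i,1,1).$$
The functions $V$ and $U$ are Lipschitz, and (3.5) says
$$U(1)\le-s_E,\qquad U(0)\ge-s_F,\qquad\int_0^1\psi\le s_\lambda .$$
To contradict (3.2), it suffices to prove
$$U'\ge-(1+\beta)\psi\quad\text{almost everywhere.} \tag{3.11}$$

Fix $0<i_0<i_1<1$ and $s\ge0$. Let $Z$ be the set of $i\in[i_0,i_1]$ where $\psi(i)$ is undefined or exceeds $s$. At a good point with $i\in[i_0,i_1]\setminus Z$ we have $a\ge1-s$ by (3.7). There are two cases.

1. If $b\le\beta s$, then $(\partial_i-\partial_j)V=a-b-1\ge-(1+\beta)s$.
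2. If $b>\beta s$, then $c=1$ by Lemma 7, so $\partial_iV=a-1\ge-s$.

Take $k\in(i_1,1)$ such that almost every point of the segment $i+j=k$ is good. We claim that
$$V(i_1,k-i_1)\ge U(i_0)-(1+\beta)s(i_1-i_0)-C|Z|. \tag{3.12}$$
Let $S$ be the set of $i\in(i_0,i_1)$ such that $(i,k-i)$ is good, $b(i,k-i)>\beta s$, and $(i',k-i)$ is good for almost every $i'\in(0,i)$. The first and third conditions hold for almost every $i$.

If $S$ is empty, integrate case 1 along $i+j=k$ to get (3.12).

Otherwise take $i^*\in S$. By the monotonicity in (3.7), $b>\beta s$ almost everywhere on the horizontal segment from $(i_0,k-i^*)$ to $(i^*,k-i^*)$. Case 2 gives
$$V(i^*,k-i^*)\ge U(i_0)-s(i^*-i_0)-C|Z|.$$
Let $i^*$ tend to $\sup S$, and then integrate case 1 along $i+j=k$ from $\sup S$ to $i_1$. This proves (3.12).

Almost every $k$ is allowed, so by continuity the left side of (3.12) may be replaced by $U(i_1)$. Now let $i_0$ be a Lebesgue point of $\psi$ at which $U$ is differentiable, and take $s>\psi(i_0)$. As $i_1\downarrow i_0$ we have $|Z|=o(i_1-i_0)$, so $U'(i_0)\ge-(1+\beta)s$. This proves (3.11), and with it Theorem 3. ∎

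## 4. Lower bounds for every domain

**Lemma 8.** Let $\Omega$ be a convex domain, $\kappa>0$ and $0<\sigma<1$. Suppose that along a sequence $\delta\to0$ there are a length $\ell=\delta^{\sigma+o(1)}$ and $N=\delta^{-\kappa+o(1)}$ points $\xi_\nu\in\partial\Omega$, each with a supporting line $\{n_\nu\cdot\xi=1\}$ of unit direction $w_\nu$, such that

* the unit normals $n_\nu/|n_\nu|$ are $\gtrsim\delta/\ell$ apart, and
* $\rho(\xi_\nu\pm\ell w_\nu)\le1+O(\delta)$.

Then $\alpha_\Omega\ge\Phi_{\kappa,\sigma}$.

*Proof.* Suppose $B_\Omega^\alpha$ is bounded on $L^p$. Any $\phi\in C_c^\infty(\mathbb R)$ can be written $\phi(v)=\int(v-s)_+^\alpha\chi(s)\,ds$, where $\chi$ is a multiple of its fractional derivative of order $\alpha+1$. The function $\chi$ is integrable and vanishes near $-\infty$. Hence
$$\phi\Big(\frac{1-\rho}\Delta\Big)=\Delta^{-\alpha}\int(1-\Delta s-\rho)_+^\alpha\chi(s)\,ds .$$
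By dilation invariance, this multiplier has $M_p$ norm $O_\phi(\Delta^{-\alpha})$.

Fix $\psi\in C_c^\infty(\mathbb R^2)$ with $\widehat\psi\ge0$, $\int\widehat\psi=1$ and $\int_{[-1/2,1/2]^2}\widehat\psi\ge0.9$. Choose $A$ with $\operatorname{supp}\psi\subset[-A/2,A/2]^2$. Choose $\phi$ with $|\phi|\le1$ and $\phi(s)=e(-As)$ on $[-1,1]$. Let $\Delta=K\delta$ for a large constant $K$, and let $T$ have multiplier $\phi((1-\rho)/\Delta)$. Set
$$\begin{aligned}g_\nu(x)&=e(x\cdot\xi_\nu)\,\psi(\Delta x\cdot\xi_\nu-A,\ \ell x\cdot w_\nu)\\&=\iint\widehat\psi(s,u)\,e(-As)\,e\big(x\cdot((1+\Delta s)\xi_\nu+\ell uw_\nu)\big)\,ds\,du .\end{aligned}$$

For $|s|,|u|\le1/2$, convexity and homogeneity give
$$\rho((1+\Delta s)\xi_\nu+\ell uw_\nu)=1+\Delta s+O(\delta).$$
At these frequencies the multiplier is $e(As)+O(A/K)$. For large $K$ it follows that $|Tg_\nu(x)|\ge1/2$ when $|x|\le c/\ell$, where $c>0$ is a small constant.

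The support of $g_\nu$ has measure $O(1/(\ell\delta))$ and lies in a sector of angle $O(\delta/\ell)$ about $n_\nu$. These sectors have bounded overlap. So $g=\sum c_\nu g_\nu$ satisfies $\|g\|_p\lesssim(N/\ell\delta)^{1/p}$ whenever $|c_\nu|=1$.

Aligning the phases at $0$ and using Bernstein's inequality gives $\|Tg\|_p\gtrsim|Tg(0)|\gtrsim N$. Random signs give a choice with $\|Tg\|_p\gtrsim N^{1/2}\ell^{-2/p}$. Thus
$$\delta^{-\alpha}\gtrsim(\ell\delta/N)^{1/p}\max\{N,\ N^{1/2}\ell^{-2/p}\},$$
which yields $\alpha\ge\Phi_{\kappa,\sigma}(p)$. ∎

*Proof of Theorem 2(a).* Cover $\partial\Omega$ by finitely many arcs, each a rotated graph of a convex Lipschitz function $\gamma$ on a compact interval. Following [SZ], partition this interval greedily. Given $x_s$, let $x_{s+1}$ be the largest point with
$$(x_{s+1}-x_s)\,\gamma''\big((x_s,x_{s+1})\big)\le\delta,$$
where $\gamma''$ is a finite measure. Each piece of the graph is within $\delta/2$ of a supporting line at its midpoint. So there are at least $N(\Omega,\delta)$ pieces in total. Every piece except the last on its arc satisfies
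$$(x_{s+1}-x_s)\,\gamma''\big((x_s,x_{s+1}]\big)\ge\delta,$$
and so has length $\gtrsim\delta$.

By pigeonholing, along a sequence $\delta\to0$ one arc contains $\delta^{-\kappa+o(1)}$ such pieces with lengths in a common range $[2\ell,4\ell)$. Keep every second one, leaving $N$ pieces. The supporting slopes at their midpoints are at least $\delta/(4\ell)$ apart. Hence $N\ell\lesssim1$ and $N\delta/\ell\lesssim1$.

Along a subsequence, $\ell=\delta^{\sigma+o(1)}$ with $\kappa\le\sigma\le1-\kappa$. Since $\rho$ is Lipschitz, Lemma 8 applies to the midpoints. ∎

## 5. The extremal domains

### 5.1. Construction

Fix $\kappa$ and $\sigma$ as in Theorem 2(b), and put
$$q=\frac{2\sigma}\kappa\ge2,\qquad\beta=\frac\kappa{1-\sigma}\le1,\qquad p_1=2+\frac2\beta .$$
The hypothesis $\sigma\ge(1+\kappa)/3$ says that $p_1\le2q$. The function $\Phi_{\kappa,\sigma}$ vanishes on $[2,p_1]$ and equals $\frac\kappa2(1-p_1/p)$ on $[p_1,2q]$. On $[2q,\infty)$ it is affine in $1/p$, with limit $\kappa$.

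Bourgain's theorem [B] says that for $q>2$ and every $M$ there is $S\subset\{0,\dots,M-1\}$ with $\#S\gtrsim_qM^{2/q}$ and
$$\Big\|\sum_{n\in S}c_ne(nx)\Big\|_{L^q[0,1]}\lesssim_q\|c\|_{\ell^2}. \tag{5.1}$$
For $q=2$ this is trivial. For each $k\ge1$, choose such a set $S_k\subset\{0,\dots,M_k-1\}$ with $\#S_k=2^k$, $M_k\sim2^{kq/2}$ and $0\in S_k$.

Let $\mathcal E_0=\{[0,1)\}$. To form $\mathcal E_k$, cut each interval of $\mathcal E_{k-1}$ into $M_k$ equal half-open pieces, keep those indexed by $S_k$, and discard the others. Then $\mathcal E_k$ consists of $N_k=2^{k(k+1)/2}$ intervals of length $\ell_k=N_k^{-q/2+o(1)}$. Factors $2^{O(k)}=N_k^{o(1)}$ will be negligible.

Let $\Theta\subset[0,1]$ be the attractor of $t\mapsto rt$ and $t\mapsto rt+1-r$, where $r=2^{-1/\beta}$. Its Assouad dimension is $\beta$. Stage $k(k+1)/2$ of its construction consists of $N_k$ closed intervals of length $\theta_k=N_k^{-1/\beta}$. Match these with $\mathcal E_k$ from left to right, writing $I\mapsto I^\sharp$.

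For $x\in[0,1)$, let $I_k(x)$ be the last interval of $\mathcal E_k$ whose left endpoint is at most $x$. These intervals are nested because $0\in S_k$. Let $g(x)$ be the unique point of $\bigcap_kI_k(x)^\sharp$. Then $g$ is nondecreasing, takes values in $\Theta$, maps each $I$ into $I^\sharp$, and is constant on each discarded piece.

Extend $g$ by $0$ to the left and by $1$ to the right. Define
$$\gamma(x)=-3+\int_0^xg,\qquad\Omega=\{\xi:|\xi_1|<2,\ \gamma(\xi_1)<\xi_2<1\}.$$
Put $\delta_k=\ell_k\theta_k$. Then $N_k=\delta_k^{-\kappa+o(1)}$ and $\ell_k=\delta_k^{\sigma+o(1)}$.

Apply Lemma 8, with $\delta=\delta_k$ and $\ell=\ell_k/2$, over the midpoints of every second interval of $\mathcal E_k$. It gives $\alpha_\Omega\ge\Phi_{\kappa,\sigma}$. Letting $p\to\infty$ in (1.1) then gives $\kappa_\Omega\ge\kappa$.

Given small $\delta$, choose $k$ with $\delta_{k+1}<\delta\le\delta_k$. Let $\mathcal J_\delta$ be the partition of $[0,1)$ into the intervals of $\mathcal E_{k+1}$ and the pieces discarded at steps $1,\dots,k+1$. It has at most $2^{O(k)}N_k=\delta^{-\kappa+o(1)}$ members. For each member $J$ there is $t\in\Theta$ with
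$$|g-t|\le\delta/|J|\quad\text{on }J. \tag{5.2}$$
The graph over $J$ therefore lies in an $O(\delta)$-cap. Hence $\kappa_\Omega=\kappa$.

### 5.2. A square function estimate

We first record a form of the decoupling inequality of [ŁW].

**Lemma 9.** Let $2\le s\le q$. Suppose that $F_n$, for $n\in S_k\times S_k$, has Fourier support in $n+[-C,C]^2$. Then, uniformly in $k$,
$$\Big\|\sum_nF_n\Big\|_s\lesssim_{q,C}\Big(\sum_n\|F_n\|_s^2\Big)^{1/2}.$$

*Proof.* Put $G(x,y)=\sum_ne(n\cdot(y-x))F_n(x)$. As a function of $x$ it has Fourier support in $[-C,C]^2$. Hence
$$|G(y,y)|^s\lesssim\int|G(x,y)|^s(1+|x-y|)^{-3}\,dx.$$
Integrate in $y$, using that $G(x,\cdot)$ is periodic. By (5.1) in each coordinate and Minkowski's inequality, the result is $\lesssim\int(\sum_n|F_n|^2)^{s/2}$. Minkowski's inequality finishes the proof. ∎

Fix a constant $C_1$. For $I\in\mathcal E_k$ let $R_I=\{\xi:\xi_1\in\bar I,\ |\xi_2-\gamma(\xi_1)|\le C_1\delta_k\}$.

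**Proposition 10.** If $4\le p\le2q$ and each $f_I$ has Fourier support in $R_I$, then
$$\Big\|\sum_{I\in\mathcal E_k}f_I\Big\|_p\le2^{O(k)}\Big\|\Big(\sum_{I\in\mathcal E_k}|f_I|^2\Big)^{1/2}\Big\|_p .$$

*Proof.* For $\tau\in\mathcal E_j$ with $j\le k$, write $f_\tau=\sum_{I\subset\tau}f_I$ and $\mathcal S_\tau=(\sum_{I\subset\tau}|f_I|^2)^{1/2}$. Call $\tau,\tau'\in\mathcal E_j$ *separated* if another member of $\mathcal E_j$ lies between them. Put $s=p/2$.

**Bilinear reduction.** We use the argument of [BG]. At a given point, choose the child $\tau'$ of $\tau\in\mathcal E_{j-1}$ maximizing $|f_{\tau'}|$. If every child separated from $\tau'$ contributes at most $2^{-j}|f_{\tau'}|$, then $|f_\tau|\le4|f_{\tau'}|$. Otherwise $|f_\tau|\le2^{3j/2}|f_{\tau'}f_{\tau''}|^{1/2}$ for a separated pair. Iterating,
$$\Big|\sum_If_I\Big|^p\le2^{O(k)}\Big(\sum_I|f_I|^p+\sum_{j\le k}\ \sum_{\substack{\tau,\tau'\in\mathcal E_j\\\text{separated}}}|f_\tau f_{\tau'}|^s\Big).$$
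Since $s\ge2$, we have $\sum_{\tau,\tau'\in\mathcal E_j}(\mathcal S_\tau\mathcal S_{\tau'})^s\le(\sum_I|f_I|^2)^{p/2}$. So it suffices to prove, for separated $\tau,\tau'\in\mathcal E_j$,
$$\|f_\tau f_{\tau'}\|_s\le2^{O(k)}\|\mathcal S_\tau\mathcal S_{\tau'}\|_s. \tag{5.3}$$

**Decoupling the product.** Let $\vartheta=\operatorname{dist}(\tau^\sharp,(\tau')^\sharp)\ge\theta_j$. Fix $t\in\tau^\sharp$ and put
$$W=\{\xi:|\xi_1|\le\ell_k,\ |\xi_2-t\xi_1|\le\ell_k\vartheta\}.$$
Below, $I\subset\tau$ and $I'\subset\tau'$ belong to $\mathcal E_k$. Each of $R_I$ and $R_{I'}$ lies in a translate of $CW$. We claim that if $F_{I,I'}$ has Fourier support in $R_I+R_{I'}+W$, then
$$\Big\|\sum_{I,I'}F_{I,I'}\Big\|_s\le2^{O(k)}\Big(\sum_{I,I'}\|F_{I,I'}\|_s^2\Big)^{1/2}. \tag{5.4}$$

Group the terms according to their ancestors $J,J'\in\mathcal E_i$, and pass from generation $i$ to generation $i+1$, for $j\le i<k$. We have $\theta_i/\theta_j\le2^{-(i-j)(i+1)/2}$. This is at most $1/M_{i+1}$ once $i-j$ exceeds a constant depending on $q$. For the boundedly many earlier steps, use Cauchy–Schwarz at total cost $2^{O(k)}$.

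At a later step, use frequency coordinates in the basis $(1,t_J),(1,t_{J'})$, where $t_J\in J^\sharp$ and $t_{J'}\in(J')^\sharp$. In this basis $(0,1)$ has coordinates $O(1/\vartheta)$, and the points of $W$ have coordinates $O(\ell_k)$. Over $J$, the graph of $\gamma$ is within vertical distance $\delta_i$ of a line of slope $t_J$. The same holds for $J'$, and $\delta_i/\vartheta\le\ell_{i+1}$.

Consequently the term belonging to the children indexed by $n\in S_{i+1}\times S_{i+1}$ has Fourier support in
$$\zeta_{J,J'}+\ell_{i+1}\big(n+[-C,C]^2\big),$$
where $\zeta_{J,J'}$ is independent of $n$. By Lemma 9 and affine invariance, this step costs $O(1)$. This proves (5.4).

**Localization.** Tile the plane by translates $U$ of a parallelogram dual to $W$, so that $|U|\sim|W|^{-1}$. Choose Schwartz functions $\psi_U$ with Fourier support in $W$ such that $|\psi_U|\ge1$ on $U$, $\|\psi_U\|_2^2\lesssim|U|$ and $\sum_U|\psi_U|^2\lesssim1$.

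Apply (5.4) to $F_{I,I'}=f_If_{I'}\psi_U$, whose Fourier support has measure $O(|W|)$. The inequalities of Bernstein and Hölder give
$$\|f_\tau f_{\tau'}\|_{L^s(U)}\le2^{O(k)}|U|^{\frac1s-\frac12}\|\mathcal S_\tau\mathcal S_{\tau'}\psi_U\|_2\le2^{O(k)}\Big(\int(\mathcal S_\tau\mathcal S_{\tau'})^s|\psi_U|^2\Big)^{1/s}.$$
Summing $s$-th powers over $U$ proves (5.3). ∎

## 6. The upper bound in Theorem 2(b)

It remains to prove $\alpha_\Omega\le\Phi_{\kappa,\sigma}$. We combine Proposition 10 and Theorem 3 by Córdoba's scheme [C2], as adapted to convex domains in [SZ, Cl]. The next lemma handles the roughness of $\rho$.

**Lemma 11.** Fix $\phi\in C^\infty(\mathbb R)$ and $\chi\in C_c^\infty((-1,1)^2)$. If $F$ is concave on $[-2,2]^2$ and $|F|\lesssim1$ there, then $m=\chi\,\phi(F)$ satisfies
$$|\check m(x)|\lesssim(1+|x|)^{-2},\qquad\int_{|x|>R}|\check m|\lesssim R^{-1/2}\quad(R\ge1).$$

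*Proof.* On $[-1,1]^2$ the gradient of $F$ is bounded, and its second derivatives are measures of bounded mass. The same therefore holds for $m$, which gives the first bound. It also gives $\|\nabla m(\cdot+y)-\nabla m\|_2^2\lesssim|y|$. By Plancherel, $\int_{|x|\sim R}|\check m|^2\lesssim R^{-3}$. Cauchy–Schwarz on dyadic annuli gives the second bound. ∎

**Reduction to one scale.** Let $\mathcal C$ be the sector from the origin spanned by the graph of $\gamma$ over $[0,1]$. Its indicator is an $L^p$ multiplier for $1<p<\infty$. Outside $\mathcal C$, the function $\rho$ agrees with the Minkowski functional of the polygon obtained by replacing that graph with its chord. By (1.1), this part of $B_\Omega^\alpha$ is bounded for every $\alpha>0$.

Up to a null set, $\mathcal C\cap\Omega$ lies in $\Sigma=[0,1)\times(-\infty,0)$. Write
$$(1-\rho)_+^\alpha=\phi_0(\rho)+\sum_\delta\delta^\alpha m_\delta,\qquad m_\delta=\phi\Big(\frac{1-\rho}\delta\Big),$$
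where $\delta$ runs over small dyadic numbers, $\phi\in C_c^\infty((1/2,2))$, and $\phi_0$ is smooth. The first term has an integrable kernel by Lemma 11. So it suffices to show
$$\|m_\delta1_\Sigma\|_{M_p}\le\delta^{-\Phi_{\kappa,\sigma}(p)-o(1)}. \tag{6.1}$$
On the support of $m_\delta1_\Sigma$ we have $|\xi_2-\gamma(\xi_1)|\le C_1\delta$ for a constant $C_1$.

**The pieces and their kernels.** Cut each $J_0\in\mathcal J_\delta$ into $O(\log(1/\delta))$ intervals $J$, each satisfying $4J\subset J_0$ or $|J|\le\delta$. Use the same subdivision for intervals $J_0$ of equal length. Put $m_J=m_\delta1_\Sigma1_J(\xi_1)$.

Let $c$ be the centre of $J$ and $\ell=\max(|J|,\delta)$. By (5.2) there is $t\in\Theta$ with $|\gamma(x)-\gamma(c)-t(x-c)|\lesssim\delta$ for $|x-c|\le2\ell$. For a large constant $C_2$, put
$$A(u,v)=(c+\ell u,\ \gamma(c)+t\ell u+C_2\delta v).$$
Then $m_J$ is supported in $A([-\frac12,\frac12]^2)$, and $(1-\rho\circ A)/\delta$ is concave and bounded on $[-2,2]^2$. Take $\chi=1$ on $[-\frac12,\frac12]^2$, and let $K_J$ be the kernel of $m_\delta\cdot(\chi\circ A^{-1})$. Then $m_J=\widehat{K_J}\,1_J(\xi_1)$.

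Lemma 11 gives $\|K_J\|_1\lesssim1$ and
$$|K_J|\lesssim\sum_{\substack{1\le R\le\delta^{-10}\\R\text{ dyadic}}}\frac{1_{RP_J}}{|RP_J|}+r_J,\qquad\|r_J\|_1\lesssim\delta^5, \tag{6.2}$$
where $P_J=\{x:|x_1+tx_2|\le1/\ell,\ |x_2|\le1/\delta\}$. After exchanging coordinates, $RP_J$ is a dilate of the tube $T_t$ with width parameter $\delta/\ell\in[\delta,1]$.

**Summation.** Let $\delta_{k+1}<\delta\le\delta_k$. The construction is identical inside all intervals of a given generation. So the intervals $J$ split into $\delta^{-o(1)}$ families $\mathcal F$ of the following form: for some $j\le k$, the family has one member in each interval of $\mathcal E_j$, and all its members have the same length.

Fix a family and let $p_1\le p\le2q$. Define $f_J$ by $\widehat{f_J}=1_J(\xi_1)\widehat f$. Since $\delta\le\delta_j$, Proposition 10 at generation $j$ gives
$$\Big\|\sum_{J\in\mathcal F}K_J*f_J\Big\|_p\le\delta^{-o(1)}\Big\|\Big(\sum_{J\in\mathcal F}|K_J*f_J|^2\Big)^{1/2}\Big\|_p. \tag{6.3}$$

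Put $\mathcal Mw(y)=\sup_{J\in\mathcal F}\int|K_J(x-y)|\,|w(x)|\,dx$. On $L^1$ this operator has norm $O(N_j)\le\delta^{-\kappa-o(1)}$. On $L^{1+\beta}$ its norm is at most $\delta^{-o(1)}$, by (6.2) and Theorem 3. Since $(p_1/2)'=1+\beta$, interpolation gives
$$\|\mathcal M\|_{L^{(p/2)'}\to L^{(p/2)'}}\le\delta^{-\kappa(1-p_1/p)-o(1)}.$$
For $w\ge0$, Cauchy–Schwarz gives
$$\int\sum_J|K_J*f_J|^2\,w\lesssim\int\sum_J|f_J|^2\,\mathcal Mw .$$
Rubio de Francia's theorem [RdF], applied in $x_1$, states that $\|(\sum_J|f_J|^2)^{1/2}\|_p\lesssim_p\|f\|_p$ for disjoint intervals $J$ and $2\le p<\infty$. By duality, (6.3) is therefore at most
$$\delta^{-\frac\kappa2(1-p_1/p)-o(1)}\|f\|_p .$$
Summing over the families proves (6.1) for $p_1\le p\le2q$.

Interpolation with $L^2$ gives (6.1) for $2\le p\le p_1$. Finally, summing the individual bounds $\|m_J\|_{M_P}\lesssim_P1$ gives $\|m_\delta1_\Sigma\|_{M_P}\le\delta^{-\kappa-o(1)}$ for every finite $P\ge2$. Interpolating between $2q$ and arbitrarily large $P$ gives (6.1) for $p>2q$. This completes the proof of Theorem 2, and hence of Theorem 1. ∎
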